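\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{algorithm}
\usepackage{algorithmic}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\indic}{\mathbb{I}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[2]{\left\langle#1, #2\right\rangle}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\Cost}{\operatorname{Cost}}
\newcommand{\Dem}{\operatorname{Dem}}
\newcommand{\Var}{\operatorname{Var}}

\title{Goemans' $\sqrt{d}$ Bound for Embedding $\ell_2^2$ into $\ell_1$ is Nearly Tight}
\author{Claude}
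\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goemans showed that points in $\R^d$ obeying the $\ell_2^2$ triangle inequalities embed into $\ell_2$, and hence into $\ell_1$, with distortion $\sqrt d$. The hypercube shows that this is optimal for $\ell_2$, but says nothing about $\ell_1$, the target that matters for \textsc{Sparsest Cut}. One proof of Goemans' theorem rests on an observation of Deshpande and Venkat \cite{DV14}: projections onto difference vectors are Lipschitz with respect to squared distances. We prove an approximate converse of this observation that uses few extra dimensions. With it, we construct $\ell_2^2$ point sets in $\R^d$ that need distortion, and even average distortion, $\Omega(\sqrt d/\log^6 d)$ in $\ell_1$. This determines the $\ell_1$ distortion of $d$-dimensional $\ell_2^2$ metrics up to a polylogarithmic factor.
\end{abstract}

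\section{Introduction}
The best known approximation algorithms for \textsc{Sparsest Cut} solve a semidefinite program, view the solution as a metric space, and embed that space into $\ell_1$. What they lose is the distortion of the embedding. This loss is now well understood as a function of the number of points. Another natural parameter is the dimension of the solution, which also lies behind the algorithms for graphs of low threshold rank \cite{GS13,DV14,DHV16,RV17}.

We begin with the definitions. Points $x_1,\dots,x_n\in\R^d$ satisfy the \emph{$\ell_2^2$ triangle inequalities} if
\[
\norm{x_i-x_j}^2+\norm{x_j-x_k}^2\ge\norm{x_i-x_k}^2\quad\text{for all } i,j,k\in[n].
\]
Points may repeat. A map $x_i\mapsto y_i\in\ell_1$ is a \emph{contraction} if $\norm{y_i-y_j}_1\le\norm{x_i-x_j}^2$ for all $i,j$. Its \emph{distortion} is the largest ratio $\norm{x_i-x_j}^2/\norm{y_i-y_j}_1$ over $x_i\neq x_j$. Its \emph{average distortion} is $\sum_{i<j}\norm{x_i-x_j}^2/\sum_{i<j}\norm{y_i-y_j}_1$, which is no larger. Given costs $c_{ij}\ge0$, the \textsc{Uniform Sparsest Cut} problem and its standard relaxation minimize, respectively,
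\[
\Phi(S)=\frac{\sum_{i<j}c_{ij}\abs{\indic_S(i)-\indic_S(j)}}{\sum_{i<j}\abs{\indic_S(i)-\indic_S(j)}}
\qquad\text{and}\qquad
\Phi(x)=\frac{\sum_{i<j}c_{ij}\norm{x_i-x_j}^2}{\sum_{i<j}\norm{x_i-x_j}^2}.
\]
Here $S$ ranges over the non-empty proper subsets of $[n]$, and $x$ over the point sets that satisfy the $\ell_2^2$ triangle inequalities and are not a single repeated point. We write $\Phi^*=\min_S\Phi(S)$.

By a theorem of Goemans, every such point set in $\R^d$ has a contraction into $\ell_1$ with distortion at most $\sqrt d$. His embedding passes through $\ell_2$, where the cube $\{0,1\}^d$ shows that $\sqrt d$ is needed \cite{Enf69}. But the cube lies isometrically in $\ell_1$. Moreover, exact triangle inequalities are very restrictive in low dimension. For example, they allow at most $2^d$ distinct points \cite{DG62}. One might therefore hope that a direct embedding into $\ell_1$ has a smaller exponent than $1/2$. We show that it does not, by proving a lower bound of
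\[
\Omega\left(\frac{\sqrt d}{\log^6 d}\right).
\]
In comparison, the best bound that we can extract from earlier work is $d^{c}$ for a very small constant $c>0$ (see Section \ref{sec:related}).

\subsection{Our Results}
The following theorem is proved in Section \ref{sec:main}.

\begin{theorem}\label{thm:main}[Main Theorem]
For every sufficiently large $d$ and every $n\ge2^d$, there are costs $c_{ij}\geq 0$ with $\Phi^*>0$, and points $x_1,\dots,x_n\in\R^d$ satisfying the $\ell_2^2$ triangle inequalities, such that
\[
\Phi(x)\le O\left(\frac{\log^6d}{\sqrt d}\right)\cdot\Phi^*.
\]
\end{theorem}

The statement in the abstract follows at once.

\begin{coro}\label{cor:main}
Every contraction of these points into $\ell_1$ has average distortion $\Omega(\sqrt d/\log^6d)$. Hence the largest $\ell_1$ distortion of a finite $\ell_2^2$ subset of $\R^d$ lies between $\Omega(\sqrt d/\log^6d)$ and $\sqrt d$, and so does the largest average distortion.
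\end{coro}

Taking $d=\lfloor\log_2n\rfloor$ shows that an integrality gap of $(\log n)^{1/2-o(1)}$, essentially the largest possible, is already witnessed by solutions of rank $\log_2 n$.

The starting point of the proof is the inequality of Deshpande and Venkat \cite{DV14} that every $\ell_2^2$ point set satisfies
\begin{equation}\label{eq:DV}
\abs{\inner{x_i-x_j}{x_k-x_l}}\le\norm{x_i-x_j}^2\quad\text{for all } i,j,k,l.
\end{equation}
They use it to round a solution. We use the following converse, proved in Subsection \ref{subsec:repair}, to build one.

\begin{prop}\label{prop:repair}
Let $v_1,\dots,v_N$ be vectors, $r>0$, and $q\ge1$ an integer. Let $\rho$ be an $\ell_1$ metric on $[N]$ with $\rho(i,j)\ge2^{-q}r$ for $i\ne j$. Suppose that for all $i,j,k,l$,
\[
\abs{\inner{v_i-v_j}{v_k-v_l}}\le\rho(i,j)\qquad\text{and}\qquad\inner{v_i-v_j}{v_k-v_j}\ge-r.
\]
Then there are random vectors $u_1,\dots,u_N$ of dimension $O(q\log(2qN))$ such that the points $(v_i,u_i)$ always satisfy the $\ell_2^2$ triangle inequalities, always $\norm{u_i-u_j}^2\le64r$, and $\E\norm{u_i-u_j}^2\le64q\,\rho(i,j)$.
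\end{prop}

In words, \eqref{eq:DV} says that a pair must be at least as far apart as its largest projection onto a difference vector. Proposition \ref{prop:repair} says that, for a nearly feasible point set, it is enough to pay a bound on this projection, times the number of scales.

\section{Previous and Related Work}\label{sec:related}
Linial, London and Rabinovich \cite{LLR95} connected sparse cuts with embeddings into $\ell_1$. Arora, Rao and Vazirani \cite{ARV09} showed that $n$-point $\ell_2^2$ metrics have average distortion $O(\sqrt{\log n})$. After work of Arora, Lee and Naor \cite{ALN08}, Chang, Naor and Ren \cite{CNR25} proved the same bound for worst-case distortion. In terms of the dimension, the best known bound is the following.

\begin{theorem}[Goemans, see {\cite[Appendix B]{MM08}}]\label{thm:goemans}
Any finite set in $\R^d$ that satisfies the $\ell_2^2$ triangle inequalities has a contraction into $\ell_2$, and hence into $\ell_1$, with distortion at most $\sqrt d$.
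\end{theorem}

Deshpande, Harsha and Venkat \cite{DHV16} derived Theorem \ref{thm:goemans} from \eqref{eq:DV}. Rabani and Venkat \cite{RV17} proved an $O(\sqrt d)$ bound on the average distortion of points that are only approximately $d$-dimensional. They noted that any improvement by a method that tolerates approximate triangle inequalities would improve on \cite{ARV09}, by the Johnson--Lindenstrauss lemma \cite{JL84}. This leaves open methods that use the exact inequalities, because Magen and Moharrami \cite{MM08} showed that $\ell_2^2$ has no analogue of that lemma.

The known lower bounds are stated in terms of $n$. Khot and Vishnoi \cite{KV15} showed that the distortion is unbounded, and Naor and Young \cite{NY18} obtained $\Omega(\sqrt{\log n})$. For average distortion, the bounds $\Omega(\log\log n)$ of \cite{DKSV06} and $\exp(\Omega(\sqrt{\log\log n}))$ of \cite{KM13} were recently improved to $\Omega(\sqrt{\log n}/(\log\log n)^3)$ in a preprint of OpenAI \cite{OAI26}.

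There is a generic way to put such an example in low dimension. If its non-zero squared distances lie in $[1,A]$, project it randomly with accuracy $1/(10A)$ and append a nearly equilateral set to restore the triangle inequalities. This uses $O(A^2\log n)$ dimensions. For the example of \cite{OAI26}, $A$ is a large power of $\log n$, and the resulting bound is $d^c$ for a very small $c$. For no example can this estimate give more than $O(d^{1/6})$, since the distortion is at most $\sqrt A$ and at most $O(\sqrt{\log n})$.

The closest work to ours is \cite{OAI26}, and we borrow its overall plan. One parameter space is discretized in many \emph{charts}, chosen so that any given direction is nearly orthogonal to the cell normals of most charts. The triangle inequalities are repaired from a global and a local bound on angles, and demands are made uniform by copying vertices. Proposition \ref{prop:repair} is a low-dimensional version of the triangle repair lemma there, with Boolean coordinates in place of Gaussian kernels.

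The vectors of \cite{OAI26} are defined in an infinite-dimensional space, and each chart of their $m$-dimensional parameter space uses $m^6$ directions. Our main change is to discretize the feature vectors instead of the parameter, one frequency at a time. All charts then share one space of dimension $m\operatorname{polylog}m$, and \eqref{eq:DV} can be checked one coordinate at a time. The cells become curved, so we also need a different analysis of cuts. As a function of $n$, our bound is weaker than that of \cite{OAI26} by a power of $\log\log n$. Our proof does not rely on any result from there.

\section{Notation and Preliminaries}

\paragraph*{Vectors and the torus}
We write $\norm{\cdot}$ for the Euclidean norm and $\T=\R/2\pi\Z$ for the circle. Expectations over $\theta\in\T^m$ are uniform. For $h:\T\to\R$ and $\theta\in\T^m$, we write $h(\theta)$ for the vector $(h(\theta_1),\dots,h(\theta_m))$. Throughout, $m=2^K$ is a sufficiently large power of two, and all implied constants are absolute.

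\paragraph*{Angles}
The $\ell_2^2$ triangle inequalities are equivalent to $\inner{x_i-x_j}{x_k-x_j}\ge0$ for all $i,j,k$.

\paragraph*{$\ell_1$ metrics and cuts}
Every finite $\ell_1$ metric is a non-negative combination of cut metrics $\abs{\indic_S(i)-\indic_S(j)}$. Therefore, for all $y_1,\dots,y_n\in\ell_1$,
\begin{equation}\label{eq:cuts}
\Phi^*\sum_{i<j}\norm{y_i-y_j}_1\le\sum_{i<j}c_{ij}\norm{y_i-y_j}_1.
\end{equation}

\paragraph*{Tail bounds and nets}
Let $Z_1,Z_2,\dots$ be independent, with $Z_j$ in an interval of length $2a_j$. By Hoeffding's inequality, $\sum_j(Z_j-\E Z_j)$ exceeds $\lambda>0$ with probability at most $\exp(-\lambda^2/(2\sum_ja_j^2))$, and likewise for its negative. The unit sphere of $\R^m$ has an $\epsilon$-net of size at most $(1+2/\epsilon)^m$.

\paragraph*{Randomized rounding}
For a real vector $y$, the integer vector $\rd(y)$ has independent coordinates. Its $i$-th coordinate is $\lfloor y_i\rfloor+1$ with probability $y_i-\lfloor y_i\rfloor$, and $\lfloor y_i\rfloor$ otherwise.

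\section{Bounded projections vs. $\ell_2^2$ triangle inequality}
Inequality \eqref{eq:DV} suggests how to design cheap edges. Suppose that all points have small coordinates in some orthonormal basis. Then a step along one basis vector has a small projection onto every difference vector. The cube has this property for one basis, and the coordinate cuts of that basis are sparse. We want it for many unrelated bases at once, so that no cut is aligned with more than a few of them. This takes three ingredients.
\begin{enumerate}
\item A way to turn small projections into exact triangle inequalities (Subsection \ref{subsec:repair}).
\item A continuous, low-dimensional set that nearly satisfies the triangle inequalities, to be discretized in each basis (Subsection \ref{subsec:curve}).
\item A family of bases in most of which any given vector is flat (Subsection \ref{subsec:bases}).
\end{enumerate}

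\subsection{Restoring the triangle inequalities}\label{subsec:repair}
A Boolean coordinate never contributes negatively to $\inner{u_i-u_j}{u_k-u_j}$. So we can sample Boolean coordinates at each scale, and only need to check that the relevant scale contributes enough.

\begin{proof}[Proof of Proposition \ref{prop:repair}]
Realize $\rho$ by points in $\ell_1$ of finite dimension. For $t>0$, partition that space by an axis-parallel grid of side $t$ with a uniformly random shift. Give the cells independent uniform bits, and let $\chi_t(i)$ be the bit of the cell containing $i$.

If $i$ and $j$ differ by $z_1,z_2,\dots$ in the coordinates, they share a cell with probability $\prod_a\max(0,1-\abs{z_a}/t)$. This lies between $1-\rho(i,j)/t$ and $e^{-\rho(i,j)/t}$. Hence
\begin{equation}\label{eq:hash}
\Pr[\chi_t(i)\ne\chi_t(j)]\le\frac{\rho(i,j)}{2t}.
\end{equation}
If $\rho(i,j)\ge t$ and $\rho(k,j)\ge t$, then with probability at least $1-2/e>1/4$ the cell of $j$ contains neither $i$ nor $k$. So in this case
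\begin{equation}\label{eq:hash2}
\Pr[\chi_t(i)=\chi_t(k)\ne\chi_t(j)]\ge\frac1{16}.
\end{equation}

For each scale $t\in\{r/2,r/4,\dots,r/2^q\}$, take $R=\lceil512\ln(2qN^3)\rceil$ independent copies of $\chi_t$ and multiply them by $\sqrt{64t/R}$. These are the $qR$ coordinates of $u_i$. Always $\norm{u_i-u_j}^2\le\sum_t64t\le64r$, and \eqref{eq:hash} gives $\E\norm{u_i-u_j}^2\le32q\,\rho(i,j)$.

Consider a scale $t$ and a triple with $\rho(i,j),\rho(k,j)\ge t$. By Hoeffding's inequality, the event in \eqref{eq:hash2} occurs in at least $R/32$ copies, except with probability $e^{-R/512}$. With probability at least $1/2$ this holds for all such scales and triples. We condition on that, which at most doubles $\E\norm{u_i-u_j}^2$.

Now let $i,k\ne j$ and $\mu=\min\{\rho(i,j),\rho(k,j),r\}$. The hypotheses give $\inner{v_i-v_j}{v_k-v_j}\ge-\mu$. Some scale satisfies $t\le\mu\le2t$. Keeping only the coordinates of that scale,
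\[
\inner{u_i-u_j}{u_k-u_j}\ge\frac{64t}{R}\cdot\frac R{32}=2t\ge\mu.
\]
The sum of the two inner products is therefore non-negative.
\end{proof}

\subsection{A low dimensional curve}\label{subsec:curve}
Next we need a closed curve whose squared chord lengths form a metric up to an additive error $O(1/m)$. Truncating the Fourier series of the circle metric would use $m$ frequencies. We first add some slack to the triangle inequality and then sample polylogarithmically many. Sampling Fourier features is a standard way to approximate a kernel \cite{RR07}. Here we sample so as to approximate its derivative.

\begin{prop}\label{prop:curve}
There are $J=O(\log^5m)$ integers $\omega_1,\dots,\omega_J\in[m]$ and weights $w_l\ge1/(Jm)$ with
\[
W:=\sum_lw_l\in[1,5]\qquad\text{and}\qquad\Lambda:=\sum_lw_l\omega_l=O(\log m),
\]
such that $\psi(t)=\sum_lw_l(1-\cos\omega_lt)$ satisfies $\psi(a)+\psi(b)-\psi(a+b)\ge-13/m$ for all $a,b\in\T$.
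\end{prop}

\begin{proof}
Let $T(t)$ be the distance from $t$ to $2\pi\Z$. Fix $a,b$, put $\mu=\min\{T(a),T(b)\}$, and write $\Delta\varphi=\varphi(a)+\varphi(b)-\varphi(a+b)$. The random choice made below does not depend on $a,b$.

For $0<\tau\le\pi$ let $T_\tau=\min\{T,\tau\}$. Then $\Delta T_\tau\ge0$, and $\Delta T_\tau\ge\tau$ if $\mu\ge\tau$. The Fourier series of the triangle function $\tau-T_\tau$ gives
\[
T_\tau(t)=\sum_{k\ge1}\frac{2(1-\cos k\tau)}{\pi k^2}\,(1-\cos kt).
\]
With $\tau_j=\pi2^{-j}$, define
\[
\psi_0=T_\pi+\frac1K\sum_{j=1}^KT_{\tau_j}=\sum_{k\ge1}a_k(1-\cos kt).
\]
Here $0\le a_k\le8/(\pi k^2)$ and $a_1\ge4/\pi$. If $\mu\ge\pi/m$, then some $\tau_j$ lies in $[\mu/2,\mu]$, so $\Delta\psi_0\ge\mu/(2K)$. Otherwise $\mu/(2K)\le1/m$. In both cases $\Delta\psi_0\ge\mu/(2K)-1/m$.

Let $\psi_1$ consist of the terms $k\le m$ of $\psi_0$. Then $0\le\psi_0-\psi_1\le6/m$, and so
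\begin{equation}\label{eq:slack}
\Delta\psi_1\ge\frac\mu{2K}-\frac{13}m.
\end{equation}

Put $\Lambda=\sum_{k\le m}ka_k$, so that $1\le\Lambda=O(K)$. Sample $\omega_1,\dots,\omega_J$ independently, taking the value $k\in[m]$ with probability $ka_k/\Lambda$. Set $w_l=\Lambda/(J\omega_l)$. Then $w_l\ge1/(Jm)$ and $\sum_lw_l\omega_l=\Lambda$. The derivative $\psi'(t)=\frac\Lambda J\sum_l\sin\omega_lt$ has expectation $\psi_1'(t)$. So the error $\eta=\psi-\psi_1$ satisfies, for each $t$,
\[
\Pr\left[\abs{\eta'(t)}>\frac1{8K}\right]\le2\exp\left(-\frac J{128K^2\Lambda^2}\right).
\]
The function $\eta'$ is $2\Lambda m$-Lipschitz. Take a union bound over $O(K^2m)$ points of $\T$ with spacing at most $1/(16K\Lambda m)$. For some $J=O(K^5)$, this yields an outcome with $\abs{\eta'}\le1/(4K)$ everywhere.

Since $\eta$ is periodic and $\eta(0)=0$,
\[
\abs{\Delta\eta}\le\abs{\eta(a)}+\abs{\eta(a+b)-\eta(b)}\le\frac{T(a)}{2K}.
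\]
By symmetry $\abs{\Delta\eta}\le\mu/(2K)$, and \eqref{eq:slack} gives $\Delta\psi\ge-13/m$. Finally, $W$ is the mean of $\psi$. The mean of $\psi_1$ is $\sum_{k\le m}a_k\in[4/\pi,4\pi/3]$, and $\abs\eta\le\pi/(4K)\le1/5$. Hence $W\in[1,5]$.
\end{proof}

List the $2J$ functions $\cos\omega_lt$ and $\sin\omega_lt$ as $h_\beta$, $\beta\in[2J]$. From now on $\omega_\beta$ and $w_\beta$ denote the frequency and weight of $h_\beta$, so that $\sum_\beta w_\beta=2W$ and $\sum_\beta w_\beta\omega_\beta=2\Lambda$. Let $D=2Jm$ and define
\[
\Psi:\T^m\to\R^D,\qquad\Psi(\theta)=\left(\sqrt{w_\beta/m}\;h_\beta(\theta)\right)_{\beta\in[2J]}.
\]
Then $\inner{\Psi(\theta)}{\Psi(\theta')}=W-\frac1m\sum_j\psi(\theta_j-\theta_j')$. In particular $\norm{\Psi(\theta)}^2=W$. Also $\E\Psi(\theta)=0$. Applying Proposition \ref{prop:curve} in each coordinate $j$, we get
\begin{equation}\label{eq:angle}
\inner{\Psi(\theta)-\Psi(\theta')}{\Psi(\theta'')-\Psi(\theta')}\ge-\frac{13}m\quad\text{for all }\theta,\theta',\theta''.
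\end{equation}

\subsection{Many unrelated bases}\label{subsec:bases}
Let $Q=m^5$ and $L=6\sqrt{\ln m}$. We use Hadamard matrices with random signs, as in \cite{AC09}.

\begin{prop}\label{prop:bases}
There are orthogonal $m\times m$ matrices $U_1,\dots,U_Q$ such that, for every $z\in\R^m$, all but at most $m$ indices $s$ satisfy $\norm{U_sz}_\infty\le L\norm z/\sqrt m$.
\end{prop}

\begin{proof}
Take an orthogonal matrix with entries $\pm1/\sqrt m$, which exists as $m$ is a power of two. Obtain each $U_s$ by multiplying its columns by independent random signs. For a fixed unit vector $z$, Hoeffding's inequality gives
\[
\Pr\left[\norm{U_sz}_\infty>(L-1)/\sqrt m\right]\le2me^{-(L-1)^2/2}\le m^{-6}.
\]
This happens for $m$ or more indices with probability at most $(Qm^{-6})^m=m^{-m}$. The sphere has a $1/\sqrt m$-net of size less than $m^m$, so some outcome is good for all net points. Moving from a net point to a unit vector within $1/\sqrt m$ of it changes $\norm{U_sz}_\infty$ by at most $1/\sqrt m$.
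\end{proof}

\section{Uniform sparsest cut in dimension $d$}\label{sec:main}
We now construct the instance of Theorem \ref{thm:main}. The chart $s\in[Q]$ writes each block of $\Psi$ in the basis given by $U_s$ and rounds it to a grid. Define
\[
y_s(\theta)=\big(m\,U_sh_\beta(\theta)\big)_{\beta\in[2J]}\in\R^D,
\]
with coordinates indexed by pairs $(\beta,i)\in[2J]\times[m]$. A \emph{label} is a pair $p=(s,b)\in[Q]\times\Z^D$ such that $\norm{b-y_s(\theta)}_\infty\le1$ for some $\theta$. We call any such $\theta$ a \emph{witness} of $p$. Let $P$ be the set of labels.

Moving each coordinate of $\theta$ by at most $m^{-3}$ moves each coordinate of $y_s(\theta)$ by at most $m\cdot m\cdot\sqrt m\cdot m^{-3}\le1$. So for every label, $b$ is within $2$ of $y_s(\theta)$ in each coordinate, for some $\theta$ in a fixed grid of $(7m^3)^m$ points. Hence
\begin{equation}\label{eq:size}
\abs P\le Q\,(7m^3)^m\,5^D=\exp\left(O(m\log^5m)\right).
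\end{equation}

Let $\nu$ be the distribution of the label $(s,\rd(y_s(\theta)))$, for independent uniform $s$ and $\theta$. The edges are sampled by Algorithm \ref{alg:edges}.

\begin{algorithm}
\caption{Sampling an edge}\label{alg:edges}
\begin{algorithmic}[1]
\REQUIRE An edge type, either \emph{cross} or a coordinate $(\beta,i)$
\ENSURE Two labels with a common witness
\STATE Pick $\theta\in\T^m$ and $s,s'\in[Q]$ independently and uniformly
\STATE $b=\rd(y_s(\theta))$ and, independently, $b'=\rd(y_{s'}(\theta))$
\IF{the type is \emph{cross}}
\STATE Output $(s,b)$ and $(s',b')$ \qquad {\tt \% one point in two charts}
\ELSE
\STATE Reset $b_{\beta,i}=\lfloor y_s(\theta)_{\beta,i}\rfloor$
\STATE Output $(s,b)$ and $(s,b+e_{\beta,i})$ \qquad {\tt \% one grid step}
\ENDIF
\end{algorithmic}
\end{algorithm}

For a symmetric function $\delta$ on $P\times P$, let $\E_{\rm cross}\delta$ and $\E_{\beta,i}\delta$ be its expectations on an edge of the given type. Define
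\[
\Dem(\delta)=\E_{p,p'\sim\nu}\,\delta(p,p'),\qquad
\Cost(\delta)=2\,\E_{\rm cross}\delta+12L\sqrt m\sum_{\beta,i}\omega_\beta\,\E_{\beta,i}\delta,
\]
where $p$ and $p'$ are independent. We first give a cheap low-dimensional solution.

\begin{prop}\label{prop:vectors}
There are points $x_p$, $p\in P$, of dimension $O(m\log^6m)$ that satisfy the $\ell_2^2$ triangle inequalities, such that $\delta(p,p')=\norm{x_p-x_{p'}}^2$ obeys
\[
\delta\le25,\qquad\Dem(\delta)\ge\frac32,\qquad\Cost(\delta)=O\left(\frac{\log^3m}{\sqrt m}\right).
\]
\end{prop}

\begin{proof}
Call $\theta$ \emph{typical} if $\norm{U_sh_\beta(\theta)}_\infty\le L$ for all $s$ and $\beta$. The entries of $h_\beta(\theta)$ are independent, have mean zero and lie in $[-1,1]$, and the rows of $U_s$ are unit vectors. By Hoeffding's inequality, $\theta$ is atypical with probability at most $2QDe^{-L^2/2}\le m^{-10}$.

Let $P_0$ be the set of labels that have a typical witness. For $p=(s,b)\in P_0$, with blocks $b_\beta\in\Z^m$, put
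\[
\hat h_{p,\beta}=\frac1mU_s^{\top}b_\beta,\qquad v_p=\left(\sqrt{w_\beta/m}\;\hat h_{p,\beta}\right)_{\beta\in[2J]}\in\R^D.
\]
For every witness $\theta$ of $p$ we have $\|\hat h_{p,\beta}-h_\beta(\theta)\|\le1/\sqrt m$, and therefore
\begin{equation}\label{eq:close}
\norm{v_p-\Psi(\theta)}\le\sqrt{2W}/m\le4/m.
\end{equation}
In particular $\norm{v_p}^2\le6$. By \eqref{eq:angle} and \eqref{eq:close}, the vectors $v_p$ satisfy the second hypothesis of Proposition \ref{prop:repair} with some $r=O(1/m)$.

Next we bound the projections. A typical witness of $z\in P_0$ shows that $\|U_s\hat h_{z,\beta}\|_\infty\le L+1/\sqrt m\le2L$ for \emph{every} chart $s$. So for $p=(s,b)$ and $p'=(s,b')$ in the same chart,
\[
\abs{\inner{v_p-v_{p'}}{v_z}}=\Big|\sum_\beta\frac{w_\beta}{m^2}\inner{b_\beta-b'_\beta}{U_s\hat h_{z,\beta}}\Big|\le\frac{2L}{m^2}\sum_\beta w_\beta\norm{b_\beta-b'_\beta}_1.
\]
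For labels in different charts we use $\abs{\inner{v_p-v_{p'}}{v_z-v_{z'}}}\le24$. Thus the first hypothesis of Proposition \ref{prop:repair} holds for the $\ell_1$ metric
\[
\rho\big((s,b),(s',b')\big)=\frac{4L}{m^2}\sum_\beta w_\beta\norm{b_\beta-b'_\beta}_1+24\cdot\indic[s\ne s'].
\]
Since $w_\beta\ge1/(Jm)$, distinct labels have $\rho\ge m^{-4}$, and we may take $q=4K$.

Let $u_p$ be the random vectors given by Proposition \ref{prop:repair}, and set $x_p=(v_p,u_p)$ for $p\in P_0$. Map all other labels to the point of one fixed label in $P_0$. The triangle inequalities hold, and $\delta\le24+64r\le25$. By \eqref{eq:size}, the dimension is $D+O(q\log(2q\abs P))=O(m\log^6m)$.

It remains to evaluate $\Dem$ and $\Cost$. In each sampling experiment, atypical values of $\theta$ affect the expectation by $O(m^{-10})$. By \eqref{eq:close},
\[
\Dem(\delta)\ge\E\norm{\Psi(\theta)-\Psi(\theta')}^2-O(1/m)=2W-O(1/m)\ge\frac32.
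\]
A cross edge with typical $\theta$ has $\delta\le(8/m)^2+64r$, so $\E_{\rm cross}\delta=O(1/m)$. These two bounds hold for every outcome of the $u_p$.

An edge $(p,p')$ of type $(\beta,i)$ with typical $\theta$ has $\rho(p,p')=4Lw_\beta/m^2$. The projection bound also gives $\norm{v_p-v_{p'}}^2\le\rho(p,p')$. So the expectation of $\delta(p,p')$ over the choice of $u$ is at most $(1+64q)\rho(p,p')$. Summing over $\beta$ and the $m$ values of $i$,
\begin{align*}
\E_u\Cost(\delta)&\le O\left(\frac1m\right)+12L\sqrt m\cdot m\sum_\beta\omega_\beta\left(\frac{(1+64q)\,4Lw_\beta}{m^2}+25m^{-10}\right)\\
&=O\left(\frac{L^2q\Lambda}{\sqrt m}\right)=O\left(\frac{\log^3m}{\sqrt m}\right).
\end{align*}
Fix an outcome whose cost is at most this expectation.
\end{proof}

Now we show that no cut is cheap. We average the cut over the charts, and test the gradient of the average against a bounded vector field. The field is the same for all charts, so it is nearly orthogonal to the cell normals of most of them. Obtaining such a field from the heat flow is a classical device in isoperimetry; see \cite{Led94}.

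\begin{prop}\label{prop:cuts}
For every $f:P\to\{0,1\}$, the cut metric $\delta(p,p')=\abs{f(p)-f(p')}$ satisfies $\Dem(\delta)\le\Cost(\delta)$.
\end{prop}

\begin{proof}
Extend $f$ by zero to $[Q]\times\Z^D$. Let $f_s(y)=\E f(s,\rd(y))$ be its multilinear interpolation in chart $s$. This function is Lipschitz. When $y$ has no integer coordinate,
\[
\partial_{\beta,i}f_s(y)=\E\big[f(s,b+e_{\beta,i})-f(s,b)\big],
\]
where $b$ is $\rd(y)$ with its $(\beta,i)$ coordinate reset to $\lfloor y_{\beta,i}\rfloor$. Each coordinate of $y_s(\theta)$ is a non-constant trigonometric polynomial, so for almost every $\theta$ none of them is an integer. Hence
\begin{equation}\label{eq:partial}
\abs{\partial_{\beta,i}f_s}\le1\qquad\text{and}\qquad\E_{\theta,s}\abs{\partial_{\beta,i}f_s(y_s(\theta))}\le\E_{\beta,i}\delta.
\end{equation}

Define the Lipschitz function $F(\theta)=\E_sf_s(y_s(\theta))\in[0,1]$. Its mean is $\bar F=\E_\nu f$. Put $V=\bar F(1-\bar F)$. Then $\Dem(\delta)=2V$, and $\E\abs{F-\bar F}\le\E_\nu\abs{f-\bar F}=2V$ by Jensen's inequality. The two ends of a cross edge are independent given $\theta$, so $\E_{\rm cross}\delta=2\,\E[F(1-F)]$. This gives
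\begin{equation}\label{eq:var}
\Var F=V-\frac12\E_{\rm cross}\delta.
\end{equation}

Let $g$ be a standard Gaussian in $\R^m$, let $F_t(\theta)=\E_gF(\theta+\sqrt{2t}\,g)$, and define
\[
\xi(\theta)=\int_0^1\nabla F_t(\theta)\,dt.
\]
Gaussian integration by parts gives
\[
\nabla F_t(\theta)=\frac1{\sqrt{2t}}\,\E_g\left[\big(F(\theta+\sqrt{2t}\,g)-\bar F\big)\,g\right].
\]
Pairing this with a unit vector shows that $\norm{\nabla F_t(\theta)}\le1/\sqrt{2t}$. Translation invariance of $\theta$ and $\E\norm g\le\sqrt m$ show that $\E_\theta\norm{\nabla F_t}\le\sqrt{m/(2t)}\cdot2V$. Integrating over $t$,
\begin{equation}\label{eq:field}
\norm{\xi(\theta)}\le\sqrt2\quad\text{for all }\theta,\qquad\E\norm\xi\le3\sqrt m\,V.
\end{equation}
The Fourier coefficients of $F_t$ are $e^{-t\norm k^2}\hat F(k)$, $k\in\Z^m$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\E\inner{\nabla F}\xi=\sum_{k\ne0}\left(1-e^{-\norm k^2}\right)|\hat F(k)|^2\ge\frac12\Var F.
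\end{equation}

We bound the left side from above. Let $z_\beta(\theta)=\big(h_\beta'(\theta_j)\,\xi_j(\theta)\big)_{j\in[m]}$, so that $\norm{z_\beta}\le\omega_\beta\norm\xi$. By the chain rule, for almost every $\theta$,
\[
\inner{\nabla F}\xi=\E_s\sum_{\beta,i}\partial_{\beta,i}f_s(y_s(\theta))\cdot m\,(U_sz_\beta)_i.
\]
For each $\theta$ and $\beta$, apply Proposition \ref{prop:bases} to $z_\beta$, which does not depend on $s$.

In the non-exceptional charts, $m\abs{(U_sz_\beta)_i}\le\sqrt2\,L\sqrt m\,\omega_\beta$. By \eqref{eq:partial}, their total contribution to $\E\inner{\nabla F}\xi$ is at most $\sqrt2\,G$, where
\[
G=L\sqrt m\sum_{\beta,i}\omega_\beta\,\E_{\beta,i}\delta.
\]
The exceptional charts form at most an $m^{-4}$ fraction. In each of them we use $m\norm{U_sz_\beta}_1\le m^{3/2}\norm{z_\beta}\le m^{5/2}\norm\xi$. By \eqref{eq:partial} and \eqref{eq:field}, their total contribution is at most
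\[
2J\cdot m^{-4}\cdot m^{5/2}\cdot3\sqrt m\,V=\frac{6J}m\,V\le\frac V4.
\]
Together with \eqref{eq:var} and \eqref{eq:parseval}, this gives $\frac12V-\frac14\E_{\rm cross}\delta\le\sqrt2\,G+\frac14V$. Therefore
\[
\Dem(\delta)=2V\le2\,\E_{\rm cross}\delta+8\sqrt2\,G\le\Cost(\delta).\qedhere
\]
\end{proof}

It remains to make the demands uniform and to choose $m$.

\begin{theorem}[Restatement of Theorem \ref{thm:main}]
For all large $d$ and all $n\ge2^d$, there are costs with $\Phi^*>0$ and an $\ell_2^2$ point set $x_1,\dots,x_n\in\R^d$ with $\Phi(x)\le O(\log^6d/\sqrt d)\cdot\Phi^*$.
\end{theorem}

\begin{proof}
Let $C$ be a large constant, and let $m$ be the largest power of two with $Cm\log^6m\le d$. Then $m=\Theta(d/\log^6d)$. The points of Proposition \ref{prop:vectors} fit in $\R^d$, and $m\abs P\le2^d\le n$ by \eqref{eq:size}.

Choose a map $\kappa:[n]\to P$ under which each label $p$ has at least $\lfloor(n-\abs P)\,\nu(p)\rfloor+1$ preimages. This is possible because these numbers sum to at most $n$. Fix one preimage $\hat p$ of each label. For uniform $i\in[n]$,
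\begin{equation}\label{eq:copies}
\Pr[\kappa(i)=p]\ge(1-1/m)\,\nu(p)\quad\text{for all }p.
\end{equation}
So we can couple a uniform $i$ with $p\sim\nu$ in such a way that $\Pr[\kappa(i)\ne p]\le1/m$.

For a symmetric function $\delta$ on $[n]\times[n]$ that vanishes on the diagonal, write $\hat\delta(p,p')=\delta(\hat p,\hat p')$. Define the costs $c_{ij}\ge0$ by the identity
\[
\sum_{i<j}c_{ij}\,\delta(i,j)=\Cost(\hat\delta)+2\,\E\,\delta(i,\hat p),
\]
where the last expectation is over the coupling.

If $\delta$ is a cut metric, take two independent copies of the coupling. The triangle inequality and Proposition \ref{prop:cuts} give
\[
\frac2{n^2}\sum_{i<j}\delta(i,j)\le\Dem(\hat\delta)+2\,\E\,\delta(i,\hat p)\le\sum_{i<j}c_{ij}\,\delta(i,j).
\]
Hence $\Phi^*\ge2/n^2$.

Now give vertex $i$ the point of its label $\kappa(i)$. By Proposition \ref{prop:vectors} and \eqref{eq:copies},
\begin{align*}
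\sum_{i<j}c_{ij}\norm{x_i-x_j}^2&\le O\left(\frac{\log^3m}{\sqrt m}\right)+\frac{50}m,\\
\frac2{n^2}\sum_{i<j}\norm{x_i-x_j}^2&\ge\left(1-\frac1m\right)^2\cdot\frac32\ge1.
\end{align*}
Therefore
\[
\Phi(x)\le\frac2{n^2}\cdot O\left(\frac{\log^3m}{\sqrt m}\right)\le O\left(\frac{\log^6d}{\sqrt d}\right)\cdot\Phi^*.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For a contraction $x_i\mapsto y_i$, inequality \eqref{eq:cuts} gives
\[
\Phi^*\sum_{i<j}\norm{y_i-y_j}_1\le\sum_{i<j}c_{ij}\norm{x_i-x_j}^2=\Phi(x)\sum_{i<j}\norm{x_i-x_j}^2.
\]
Theorem \ref{thm:main} now gives the lower bounds. The upper bounds are Theorem \ref{thm:goemans}.
\end{proof}

\section{Conclusion}
Embedding a $d$-dimensional $\ell_2^2$ metric directly into $\ell_1$ can save at most a polylogarithmic factor over embedding it into $\ell_2$ in the worst case, even with exact triangle inequalities and even on average. We have not tried to optimize the power of $\log d$, and we do not know whether it can be removed. Is the right bound $\Theta(\sqrt d)$, or is there an embedding with distortion $o(\sqrt d)$? Also, Proposition \ref{prop:repair} needs the projections to be controlled by an $\ell_1$ metric. A version for general $\ell_2^2$ metrics might bear on dimension reduction with small average distortion, a possibility raised in \cite{DHV16}.

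\end{document}
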